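\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\g}{\mathfrak g}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
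\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}

\begin{document}

\begin{center}
  \LARGE\bfseries Multi-moment maps and flops\\ in the Laplacian flow
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
  We use the multi-moment map of $\SU(3)$ to reduce the equation for
  invariant solitons of the $G_2$ Laplacian flow to a relaxation system
  on a triangle.  Every invariant closed $G_2$-cone over the flag
  manifold that is not torsion-free is shown to be the asymptotic cone
  of a complete expander.  This proves a conjecture of Haskins, Juneman
  and Nordstr\"om.  We then carry out on compact manifolds the surgery
  that the conjecture predicts: a coassociative $\CP^2$ shrinks to a
  point and a different one emerges.  We give a simply-connected
  example in which the second Betti number drops by one as the flow
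  passes the singular time.
\end{abstract}

\tableofcontents

\section{Introduction}

A closed $G_2$-structure on a seven-manifold is a closed
three-form~$\phi$ whose pointwise stabiliser is the compact
group~$G_2$.  It determines a metric~$g$ and a torsion two-form
$\tau=d^*\phi$, and if $\tau=0$ then the holonomy of~$g$ lies in~$G_2$.
Bryant~\cite{Bryant} proposed removing the torsion by means of the
Laplacian flow $\partial_t\phi=d\tau$.  On a compact manifold the flow
exists for a short time~\cite{BX}, and it continues while the curvature
and $\nabla\tau$ stay bounded~\cite{LW}.  To use it as an existence
tool one also needs a way of passing a singular time.  For the Ricci
flow, Feldman, Ilmanen and Knopf~\cite{FIK} found one such way: a
shrinking soliton collapses to a cone, and an expanding soliton with
different topology comes out of the same cone.

There is a natural candidate for such a transition in $G_2$-geometry.
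Haskins and Nordstr\"om~\cite{HN} found an explicit $\SU(3)$-invariant
shrinker on $\Lambda^2_-\CP^2$, asymptotic to a cone over the flag
manifold $\SU(3)/T^2$.  The flag manifold fibres over $\CP^2$ in three
ways, so the cone has three smoothings; these are the three branches
studied by Atiyah and Witten~\cite{AW}.  Haskins, Juneman and
Nordstr\"om~\cite{HJN} classified the complete
$\operatorname{Sp}(2)$-invariant expanders, which correspond to
$\SU(3)$-invariant ones with an extra involution, and found that none
has the shrinker's cone.  They conjectured that an $\SU(3)$-invariant
expander with this cone does exist.  They also suggested that the flow
then performs a surgery, replacing one $\CP^2$ by another.

In this paper we prove their conjecture and show that the surgery takes
place on compact manifolds.  To our knowledge the Laplacian flow has
not previously been continued through a singularity.  The starting
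point is the multi-moment map that Madsen and Swann~\cite{MS} attach to
a group of symmetries of a closed form.  Its norm is a radial
coordinate that depends on the three-form alone and not on the metric.
In this coordinate the positivity of the form is a convex condition,
the cones are the points of a triangle, and the soliton equation obeys
a maximum principle and a comparison principle.

We set up this description in Section~\ref{sec:invariant}.  In
Section~\ref{sec:expanders} we combine the two principles with a degree
argument.  The outcome, Theorem~\ref{thm:expander}, is that every
invariant cone with non-zero torsion is the asymptotic cone of a
complete expander.  Section~\ref{sec:surgery} transplants the resulting
self-similar flow into any compact closed $G_2$-structure containing a
suitable coassociative~$\CP^2$.  The two halves of this construction
have precedents for the Ricci flow, due to Stolarski~\cite{Stolarski}
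before the singular time and to Gianniotis and Schulze~\cite{GS} after
it; here they are solved together as one equation.  Finally,
Section~\ref{sec:example} finds the required $\CP^2$ in a twisted
connected sum.  This gives Theorem~\ref{thm:example}: a Laplacian flow,
starting in the cohomology class of a structure with holonomy~$G_2$,
that passes through a singularity and changes the topology of the
manifold.

\section{Invariant closed $G_2$-structures}
\label{sec:invariant}

Let $Z=\SU(3)/T^2$.  We take the following facts from~\cite{CS,HN}.
There are no invariant one-forms on~$Z$.  The invariant two-forms are
spanned by $\omega_1,\omega_2,\omega_3$, one for each root plane, and
the invariant three-forms by $\alpha_\pm$, with
\begin{equation}\label{eq:structure}
  d\omega_i=\tfrac12\alpha_+,\quad
  d\alpha_-=-2\sum_{j<k}\omega_j\wedge\omega_k,\quad
  \omega_i^2=0=\omega_i\wedge\alpha_\pm .
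\end{equation}
For positive functions $f_i(s)$ put $\omega=\sum f_i^2\omega_i$ and
$f=f_1f_2f_3$.  Then
\begin{equation}\label{eq:phi}
  \phi=ds\wedge\omega+f\alpha_+,\qquad
  {*\phi}=\tfrac12\omega^2-f\,ds\wedge\alpha_-
\end{equation}
is a $G_2$-structure for which $s$ is arc length.  It is closed exactly
when
\begin{equation}\label{eq:potential}
  \phi=dB,\qquad B=2\sum A_i\omega_i,\qquad A_1+A_2+A_3=f
\end{equation}
for some functions $A_i(s)$.

\subsection{The multi-moment map}

Write $\g=\mathfrak{su}(3)$ and let $\cP$ be the kernel of the bracket
$\Lambda^2\g\to\g$.  A \emph{multi-moment map} for a closed invariant
three-form~$\phi$ is an equivariant map $\nu$ to~$\cP^*$ with
$d\langle\nu,\mathsf p\rangle=\mathsf p\hook\phi$ for all
$\mathsf p\in\cP$.  By~\cite[\S3.2]{MS} it is unique, as $b_2(\g)=0$,
and for an invariant primitive~$B$ it is given by
$\langle\nu,\mathsf p\rangle=B(\mathsf p)$.

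\begin{lemma}
  The multi-moment map of~\eqref{eq:potential} is $\nu=f\nu_0$, where
  $\nu_0\colon Z\to\cP^*$ is nowhere zero and independent of~$\phi$.
\end{lemma}

\begin{proof}
  Evaluation at a point of~$Z$ turns an invariant two-form into an
  element of $\Lambda^2\g^*$, which is closed if and only if the form
  is.  As $b_2(\g)=0$, the closed elements are those that
  annihilate~$\cP$.  By~\eqref{eq:structure} the three forms $\omega_i$
  therefore have the same non-zero restriction to~$\cP$.
\end{proof}

So $f$ is the norm of~$\nu$, up to a constant, and we take it as our
coordinate on $C=(0,\infty)\times Z$.  A dot will always denote
$f\,\partial/\partial f$.  Put
\[
  p=\frac{\partial A}{\partial f},\qquad q=\frac Af,\qquad
  \cT=\{p\in\bR^3: p_i>0,\ p_1+p_2+p_3=1\}.
\]
The form~\eqref{eq:potential} is of type~\eqref{eq:phi} exactly when
$p$ takes values in the open triangle~$\cT$, a convex condition on~$A$.
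In that case
\begin{equation}\label{eq:mu}
  f_i^2=\frac{2fp_i}{\sqrt\mu},\qquad ds=\sqrt\mu\,\frac{df}f,
  \qquad\text{where }\mu=4(fp_1p_2p_3)^{2/3}.
\end{equation}
The cones are the structures $A=fp^*$ with $p^*\in\cT$ constant.  We
call this the \emph{cone~$p^*$}.

\subsection{Singular orbits}

For each $k$ there is a fibration $Z\to\CP^2$ on whose fibres
$\omega_k$ is an area form.  It identifies $C$ with the complement of
the zero section in a copy $N_k$ of $\Lambda^2_-\CP^2$, with $f$ a
multiple of the fibre norm.

Take $k=1$.  Then $\Theta=f(\omega_2+\omega_3)$ is the restriction of
the tautological form of the multi-phase space $\Lambda^2T^*\CP^2$,
cf.~\cite[\S4.1]{MS}.  The form $\omega_2-\omega_3$ is a multiple of
the Fubini--Study form.  The form $\Pi=f^3\omega_1$ is smooth, and
along the zero section $d\Pi$ is a volume form on the fibres.  We have
\[
  B=\frac{2A_1}{f^3}\,\Pi+\frac{A_2+A_3}f\,\Theta
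  +(A_2-A_3)(\omega_2-\omega_3).
\]
Hence $B$ is smooth on~$N_1$ if $A_1/f^3$ and $A_2-A_3$ are smooth
functions of~$f^2$.  Along the zero section $dB$ then has the shape
\begin{equation}\label{eq:split}
  c\,e^{123}+\sum e^i\wedge\Sigma_i
\end{equation}
on $\bR^3\oplus\bR^4$, where the wedge product is definite on the span
of the $\Sigma_i\in\Lambda^2(\bR^4)^*$.  For $c\ne0$ such a form lies
in one of the two open orbits of three-forms; it is a $G_2$-form for
just one sign of~$c$.  So if $A_1/f^3$ is positive at $f=0$, then $dB$,
being a limit of $G_2$-forms, is a $G_2$-structure along the zero
section too.

\subsection{The flow equation}

Define $h\colon\cT\to\bR^3$ by $h_i(p)=4p_i(|p|^2-p_i)$.

\begin{proposition}\label{prop:flow}
  A family $A(f,t)$ satisfies $\partial_tB=\tau+Y\hook\phi$ for some
  radial vector field~$Y$ if and only if
  \begin{equation}\label{eq:flow}
    \partial_tA=\frac f\mu\bigl(\dot p-h(p)\bigr).
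  \end{equation}
  It is then a Laplacian flow up to diffeomorphisms.
\end{proposition}

\begin{proof}
  Write $\tau=\sum T_if_i^2\omega_i$.  The relation
  $\tau\wedge{*\phi}=0$ says $\sum T_i=0$.  Then
  $d{*\phi}=\tau\wedge\phi$ gives
  \[
    T_i=\frac{2f}{f_j^2f_k^2}-\frac d{ds}\log(f_j^2f_k^2),
    \qquad\{i,j,k\}=\{1,2,3\}.
  \]
  By~\eqref{eq:mu} this equals $\mu^{-1/2}(\dot p_i/p_i+4p_i)$ plus a
  term independent of~$i$.  Now $Y\hook\phi$ is a multiple of
  $\sum p_i\omega_i$, and the multiple is fixed by
  $\sum\partial_tA_i=0$.  The coefficient of $\omega_i$ in
  $\tau+Y\hook\phi$ is thus
  $f_i^2(T_i-\sum_jp_jT_j)=2f(\dot p_i-h_i)/\mu$.
\end{proof}

In particular, the torsion-free cone is the barycentre of~$\cT$.
Equation~\eqref{eq:flow} is preserved by the dilations
$D_a(f,t)=(a^3f,a^2t)$, with $A$ of weight three.  A solution fixed by
all~$D_a$ has $\partial_tA=\lambda f(q-p)$, where $\lambda=3/(2t)$.
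Such solutions therefore correspond to solutions of
\begin{equation}\label{eq:soliton}
  \dot p=h(p)+\lambda\mu(q-p),\qquad \dot q=p-q .
\end{equation}
These are solitons: $d\tau=\lambda\phi+\mathrm L_X\phi$ with $X$
radial.  They are \emph{expanders} for $\lambda>0$ and
\emph{shrinkers} for $\lambda<0$.

\begin{example}\label{ex:shrinker}
  For $t<0$, the shrinker of~\cite[Theorem~D]{HN} on~$N_1$ has $f_1=s$
  and $f_2^2=f_3^2=s^2/4-3t/2$.  In our notation
  \[
    f=\tfrac14s^3-\tfrac32ts,\qquad A_1=\tfrac16s^3,\qquad A_2=A_3,
  \]
  and substitution confirms~\eqref{eq:soliton}.  As $t\to0$ it
  converges smoothly on~$C$ to the cone $(\frac23,\frac16,\frac16)$.
\end{example}

\section{Expanding solitons}
\label{sec:expanders}

We state the existence result and its main consequence first, and give
the proof afterwards.

\begin{theorem}\label{thm:expander}
  Suppose $p^*\in\cT$ is not the barycentre and that $p^*_k\le p^*_i$
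  for all~$i$.  Then $N_k$ carries a complete $\SU(3)$-invariant
  expander asymptotic to the cone~$p^*$.  More precisely,
  $(f\partial_f)^j(q-p^*)=O(f^{-2/3})$ as $f\to\infty$, for each
  $j\ge0$.
\end{theorem}

The cone of Example~\ref{ex:shrinker} satisfies the hypothesis for
$k=2$ and $k=3$.  For such a~$k$ consider the smooth eight-manifold
\[
  \cN=\bigl(N_1\times(-\infty,0)\bigr)\cup\bigl(C\times\{0\}\bigr)
  \cup\bigl(N_k\times(0,\infty)\bigr).
\]

\begin{corollary}\label{cor:flop}
  For $k=2,3$ there is a smooth family $\bar\phi(t)=d\bar B(t)$ of
  closed $G_2$-structures on the slices of~$\cN$, equal to the shrinker
  for $t<0$ and to an expander for $t>0$.  It satisfies
  $D_a^*\bar\phi=a^3\bar\phi$ and
  $\partial_t\bar B=\tau+Y\hook\bar\phi$ with $Y$ smooth.
\end{corollary}

\begin{proof}
  The solutions for $t<0$ and $t>0$ converge smoothly on compact
  subsets of~$C$ to the same cone as $t\to0$.  By~\eqref{eq:flow} all
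  their time derivatives converge too, and the limits depend only on
  the cone.  The field $Y$ is smooth across the singular orbits because
  $Y\hook\bar\phi=\partial_t\bar B-\tau$ is.
\end{proof}

This is the conjecture of~\cite{HJN}.  For the rest of the section we
take $k=1$ and, by scaling, $\lambda=1$.

\subsection{Local solutions and comparison}

Near the singular orbit write
\[
  p_1=f^2z^3,\quad A_1=f^3a,\quad A_2-A_3=b,\quad p_2-p_3=fe,
\]
and put $\kappa=4(p_2p_3)^{2/3}$, so that $\mu=f^2z^2\kappa$.  We have
\begin{equation}\label{eq:norm}
  4(|p|^2-p_1)=2(1-p_1)(1-3p_1)+2(p_2-p_3)^2 ,
\end{equation}
and \eqref{eq:soliton} becomes
\begin{align*}
  3\dot z&=z(-8p_1+6p_1^2+2f^2e^2)+f^2\kappa(a-z^3), &
  \dot b&=f^2e,\\
  \dot e&=-3e+e(6p_1^2+2f^2e^2)+\kappa z^2(b-f^2e), &
  \dot a&=z^3-3a .
\end{align*}
The right-hand sides are analytic in $(f^2,z,b,a,e)$ while
$p_2,p_3>0$.  At $f=0$ they vanish when $a=z^3/3$ and
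$e=\kappa z^2b/3$, and their Jacobian there is triangular with diagonal
$(0,0,-3,-3)$.  The standard theorem on singular initial value
problems~\cite[Theorem~4.7]{FH} therefore applies in the
variable~$f^2$.  It gives a unique solution, smooth in~$f^2$, for each
initial value $(z_0,b_0)\in\bR^2$ of $(z,b)$, and this solution depends
continuously on $(z_0,b_0)$.

For $z_0>0$ the solution defines an expander near the zero section
of~$N_1$, and we continue it for as long as $p\in\cT$.  For $z_0=0$ it
is $z=a=e=0$, $b=b_0$, and exists for all~$f$.  Changing the sign
of~$b_0$ interchanges the indices $2$ and~$3$.

Let $U$ be the set of $(z_0,b_0)$, with $z_0>0$, for which $q$ lies
in~$\cT$ at some value of~$f$.  This set is open.

\begin{lemma}\label{lem:conical}
  For $(z_0,b_0)\in U$ the solution exists for all~$f$ and is complete.
  It is asymptotic, in the sense of Theorem~\ref{thm:expander}, to a
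  cone $\Phi(z_0,b_0)\in\cT$.  The map $\Phi$ is continuous.
\end{lemma}

\begin{proof}
  Let $m$ be the least of the six numbers $p_i,q_i$.  If $m=q_i$ then
  $\dot q_i\ge0$.  If $m=p_i$ then $\dot p_i\ge0$, since $|p|^2$ is an
  average of the~$p_j$.  So once $m$ is positive it is non-decreasing,
  and the solution exists for all~$f$.  Completeness follows
  from~\eqref{eq:mu}.

  Put $\varepsilon=f^{-2/3}$, $W=(p-q)/\varepsilon$ and
  $M(p)=\varepsilon\mu\ge4m^2$.  Then
  \[
    \dot W=\varepsilon^{-1}\bigl(h(p)-M(p)W\bigr)-\tfrac13W,\qquad
    \dot q=\varepsilon W,\qquad p=q+\varepsilon W .
  \]
  Hence $W$ is bounded, locally uniformly on~$U$.  So $p$ and $q$
  converge locally uniformly to a common limit, at
  rate~$O(\varepsilon)$.  If the first $j-1$ derivatives of~$W$ are
  bounded, then the $j$th solves a linear equation with coefficient
  $-M/\varepsilon+O(1)$ and inhomogeneous term $O(1/\varepsilon)$.  It
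  is therefore bounded as well.
\end{proof}

\begin{lemma}\label{lem:order}
  Let $(z_0,b_0)\in U$.  Suppose $u=p_i-p_j$ and $v=q_i-q_j$ are
  non-negative and not both zero at some value of~$f$.  Then
  $\Phi_i>\Phi_j$.
\end{lemma}

\begin{proof}
  The pair $(u,v)$ solves the linear system
  \begin{equation}\label{eq:pair}
    \dot u=\bigl(4(|p|^2-p_i-p_j)-\mu\bigr)u+\mu v,\qquad
    \dot v=u-v .
  \end{equation}
  The off-diagonal coefficients are positive, so $u,v>0$ for all
  larger~$f$.  Put $\zeta=\dot v/v=u/v-1>-1$.  Wherever $\zeta<0$ we
  have
  \[
    \dot\zeta\ge-4(1+\zeta)-(\mu+1)\zeta-\zeta^2\ge-4-\mu\zeta .
  \]
  Since $\mu\ge cf^{2/3}$, the negative part of $\zeta$ is
  $O(f^{-2/3})$.  Thus $\log v$ is bounded below.
\end{proof}

Applying the lemma for small~$f$ shows that
\begin{equation}\label{eq:sign}
  \Phi_2-\Phi_3\ \text{ has the same sign as }\ b_0 .
\end{equation}
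It also shows that $\Phi_1<\Phi_2=\Phi_3$ on the axis $b_0=0$, which is
contained in~$U$.

\begin{lemma}\label{lem:least}
  Suppose $(z_0,b_0)\in U$ and $\Phi_1\le\min(\Phi_2,\Phi_3)$.  Then
  $0<q_1<p_1<\min(p_2,p_3)$ for all~$f$.  In particular, $q_1$
  increases from $0$ to~$\Phi_1$.
\end{lemma}

\begin{proof}
  The inequalities hold for small~$f$.  Suppose $u=p_1-p_j$ has a first
  zero.  There $\dot u\ge0$, so $v\ge0$ by~\eqref{eq:pair}.  Also
  $v\ne0$, as \eqref{eq:pair} is linear and $u\not\equiv0$.
  Lemma~\ref{lem:order} now gives $\Phi_1>\Phi_j$, a contradiction.  So
  $p_1$ is the least coordinate of~$p$ and $h_1(p)>0$.  At a first zero
  of $p_1-q_1$ its derivative would be $h_1(p)>0$, which is impossible.
\end{proof}

\subsection{Properness and degree}

\begin{proposition}\label{prop:proper}
  Let $\delta>0$ and consider the points of~$U$ with
  $\Phi_1\le\min(\Phi_2,\Phi_3)$.
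  \begin{enumerate}
  \item[(i)] Among those with $\Phi_1\le\frac13-\delta$, the parameter
    $z_0$ is bounded above.
  \item[(ii)] Among those with $\Phi_1\ge\delta$, the parameter $z_0$
    is bounded away from zero and $b_0$ is bounded.
  \item[(iii)] Those with $\delta\le\Phi_1\le\frac13-\delta$ form a
    compact subset of~$U$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  We use Lemma~\ref{lem:least} throughout.

  (i) Put $y=1/p_1>3$.  Since $q_1>0$ and $\mu\le f^{2/3}$,
  equation~\eqref{eq:norm} gives
  \[
    \dot y\le-\frac{2(y-1)(y-3)}y+f^{2/3}y .
  \]
  The first term on the right is at most $8-2y$, and $f^2y\to z_0^{-3}$
  as $f\to0$.  Integrating, we get $y\le e^{3/2}(z_0^{-3}f^{-2}+4)$ for
  $f\le1$.  So $y\le23$ on the interval $z_0^{-3/2}\le f\le1$.  The
  same term is also at most $-\frac43(y-3)$, so on that interval
  \[
    y-3\le20\,(z_0^{3/2}f)^{-4/3}+12f^{2/3}.
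  \]
  Fix $f_*\le1$ with $12f_*^{2/3}\le\delta$.  The number $q_1(f_*)$ is
  the average of $p_1$ over $[0,f_*]$.  As $z_0\to\infty$ its lower
  limit is thus at least $1/(3+\delta)>\frac13-\delta$.  This is
  incompatible with $q_1<\Phi_1\le\frac13-\delta$.

  (ii) Let $F$ be the value of~$f$ at which $q_1=\delta/2$.  For
  $f\ge F$ all $p_i$ exceed $\delta/2$, so
  $\mu\ge\mu_0:=\delta^2f^{2/3}$.  The function $w=p_1-q_1\in(0,1)$
  satisfies $\dot w\le4-\mu_0w$.  An integration by parts gives
  \[
    \frac\delta2\le\int_F^\infty w\,\frac{df}f
    \le\int_F^\infty\frac{4-\dot w}{\mu_0}\,\frac{df}f
    \le\frac7{\delta^2F^{2/3}} .
  \]
  Hence $F\le F_0$ for a constant $F_0$ depending only on~$\delta$.

  Suppose $b_0\ge4F_0$.  We have $A_3\le f-b_0/2$, so on $[F_0,2F_0]$
  \[
    \dot p_3\le4+\delta^2F_0^{2/3}\Bigl(1-\frac{b_0}{4F_0}\Bigr).
  \]
  As $p_3$ stays in $(0,1)$, this bounds $b_0$ above.  By symmetry
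  $b_0$ is bounded below.

  If $z_0\to0$ with $b_0$ bounded, then continuous dependence at
  $z_0=0$ gives $p_1\to0$ uniformly on $[0,F_0]$.  This contradicts
  $q_1(F_0)\ge\delta/2$.

  (iii) By (i) and~(ii), any sequence of such points has a subsequence
  converging to some $(z_0,b_0)$ with $z_0>0$.  The limiting solution
  satisfies $0<q_1\le p_1\le\min(p_2,p_3)$ wherever it is defined, with
  $q_1$ non-decreasing.  So it exists for all~$f$, and $p_i\ge\delta/2$
  for $f\ge F_0$.  Each $A_i$ is then eventually positive.  The limit
  lies in~$U$, where $\Phi$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expander}]
  Let $\cW=\{p\in\cT:p_1<p_2,\ p_1<p_3\}$, a convex open set.  By
  Proposition~\ref{prop:proper}(iii), the map
  $\Phi\colon\Phi^{-1}(\cW)\to\cW$ is proper, so it has a degree.  We
  compute this in the coordinates $(p_1,p_2-p_3)$ at the point
  $(\frac16,0)$.

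  By~\eqref{eq:sign} the preimage of this point lies on the axis
  $b_0=0$.  Along the axis, parts (i) and~(ii) of the proposition show
  that $\Phi_1\to0$ as $z_0\to0$ and $\Phi_1\to\frac13$ as
  $z_0\to\infty$.  So the preimage lies inside a thin rectangle
  $[z_-,z_+]\times[-\epsilon,\epsilon]\subset\Phi^{-1}(\cW)$ with
  $\Phi_1<\frac16$ on its left side and $\Phi_1>\frac16$ on its right
  side.  By~\eqref{eq:sign}, $\Phi_2-\Phi_3$ is negative on the bottom
  and positive on the top.  The degree is therefore~$1$, and $\Phi$ is
  onto~$\cW$.

  Any $p^*$ as in the theorem is a limit of points of~$\cW$ and has
  $0<p^*_1<\frac13$.  Proposition~\ref{prop:proper}(iii) shows that it
  is in the image of~$\Phi$ too.
\end{proof}

\section{Flow through a singularity}
\label{sec:surgery}

We now place the flow of Corollary~\ref{cor:flop} inside a compact
manifold.  Recall that a four-dimensional submanifold $L$ is
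coassociative if $\phi|_L=0$.  The map $v\mapsto(v\hook\phi)|_L$ then
identifies the normal bundle with $\Lambda^2_-L$, for one of the two
orientations of~$L$.

\begin{definition}
  A \emph{negative plane} in $(M,\phi)$ is an embedded coassociative
  submanifold $L$ that, with this orientation, is diffeomorphic
  to~$\CP^2$.  Identify a neighbourhood of~$L$ with a disc bundle
  in~$N_1$.  The \emph{flops} $M_2$ and~$M_3$ of $M_1=M$ are obtained by
  replacing it with the corresponding disc bundle in $N_2$ or~$N_3$.
\end{definition}

For $k\in\{2,3\}$ put
\[
  \cM_T=\bigl(M_1\times[-T,0)\bigr)\cup
  \bigl((M\setminus L)\times\{0\}\bigr)\cup\bigl(M_k\times(0,T]\bigr).
\]
Near the singular orbits this agrees with~$\cN$.  The natural length
scale on~$\cN$ is the smooth positive function
\[
  \rho=(f^4+t^6)^{1/12}.
\]
We define $\rho$ on $\cM_T$ by the same formula, after extending $f$ as
a smooth positive function on $M\setminus L$.

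\begin{theorem}\label{thm:surgery}
  Let $\phi$ be a closed $G_2$-structure on a compact manifold~$M$
  containing a negative plane, and let $k\in\{2,3\}$.  For some $T>0$
  there is a smooth family $\phi(t)$ of closed $G_2$-structures on the
  slices of~$\cM_T$ with the following properties.
  \begin{enumerate}
  \item[(i)] $\partial_t\phi=d\tau+\mathrm L_X\phi$ for a smooth vector
    field $X$ tangent to the slices.
  \item[(ii)] $|\nabla^j(\phi(t)-\bar\phi(t))|\le C_j\rho^{1-j}$ for
    all $j\ge0$, on a fixed neighbourhood of the singular orbits.
  \item[(iii)] $\phi(-T)$ is joined to $\phi$ by a path of cohomologous
    closed $G_2$-structures.
  \item[(iv)] For $t\le0$ the family does not depend on~$k$.
  \end{enumerate}
\end{theorem}

Integrating $X$ turns this family into Laplacian flows on
$M_1\times[-T,0)$ and on $M_k\times(0,T]$.  By~(ii), the set
$\{\rho\le\epsilon\}$ has diameter $O(\epsilon)$ in each slice.  So as
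$t\to0$ both flows converge in the Gromov--Hausdorff sense to the same
compact space, which has one conical singularity.  Away from that point
the convergence is smooth, up to diffeomorphisms.  Parabolic blow-up
gives the shrinker before the singular time and the expander after it.
In particular the torsion blows up as $t\to0$, and by~(iv) the same
singular flow has two continuations.

\subsection{An approximate solution}

The first step is to bring $\phi$ into the multi-phase space form near
the plane.  The cut-off used is the one in Gromov's local flexibility
lemma, see~\cite{BH}.

\begin{lemma}\label{lem:normal}
  Let $L$ be a negative plane.  Then $\phi$ can be deformed through
  cohomologous closed $G_2$-structures to one that near~$L$ is
  isomorphic to~\eqref{eq:potential} on~$N_1$, with $A_1=f^3$ and
  $A_2=A_3$.
\end{lemma}

\begin{proof}
  Identify a neighbourhood of~$L$ with a disc bundle in the normal
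  bundle~$E$, using the exponential map.  Join the induced metric $g_0$
  on~$L$ to a Fubini--Study metric by a path~$g_\sigma$,
  $0\le\sigma\le1$.  Extend $j_0(v)=(v\hook\phi)|_L$ to a path of
  isomorphisms $j_\sigma\colon E\to\Lambda^2_-(g_\sigma)$.  Let $\Theta$
  be the tautological form on $\Lambda^2T^*L$.  Choose a two-form
  $\Pi_E$ such that $d\Pi_E$ is the fibre volume form along~$L$.

  Along~$L$ the closed forms $d(j_\sigma^*\Theta+\Pi_E)$ have the
  shape~\eqref{eq:split} with $c\ne0$.  For $\sigma=0$ the form agrees
  with $\phi$ there, so all of them are $G_2$-forms along~$L$.  For
  $\sigma=1$ it differs there from the model in the statement only by a
  positive factor in~$c$.  Adding a linear segment at each end, we
  obtain a smooth path of closed forms $\phi_\sigma$ from $\phi$ to the
  model.  They are $G_2$-forms near~$L$ and pull back to zero on~$L$.

  The radial homotopy operator gives $\phi_\sigma=\phi+d\beta_\sigma$,
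  where $\beta_0=0$ and $\partial_\sigma\beta_\sigma=O(r)$, with $r$
  the distance to~$L$.  Choose $\theta(r)\in[0,1]$ equal to~$1$ near
  $r=0$, zero for $r\ge\epsilon$, and with $|d\theta|\le\epsilon/r$.
  Then
  \[
    \phi+d\bigl(\beta_{\sigma\theta(r)}\bigr)
    =\phi_{\sigma\theta(r)}+O(\epsilon),\qquad 0\le\sigma\le1,
  \]
  is the required deformation once $\epsilon$ is small.
\end{proof}

Suppose this model holds for $f\le f_*$, and let
$p^*=(\frac23,\frac16,\frac16)$.  The point $A(f_*)/f_*$ lies in the
open convex set~$\cT$.  We may therefore choose a new smooth function
$p\colon[0,f_*]\to\cT$ that equals $p^*$ near~$0$, is unchanged
near~$f_*$ and has the same integral as before.  This gives a closed
$G_2$-structure $\phi_0$ on $M\setminus L$ that is equal to the
cone~$p^*$ near~$L$.  After a homothety, to be undone at the end, we
assume that this holds for $f<7$.

Let $\chi_a(f)$ be a cut-off equal to~$1$ for $f\le a$ and to~$0$ for
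$f\ge a+1$.  With $\tau_0$ the torsion of~$\phi_0$, put
\[
  \tilde B=\chi_5\bigl(\bar B(t)-\bar B(0)\bigr)+(1-\chi_5)\,t\tau_0,
  \qquad\tilde\phi=\phi_0+d\tilde B,\qquad\tilde Y=\chi_5Y .
\]
For $f\le5$ we have $\tilde\phi=\bar\phi$.  So for small~$T$ this is a
smooth family of closed $G_2$-structures on~$\cM_T$.  Let $\tilde\tau$
be its torsion.  The error
\[
  \mathcal E=\tilde\tau+\tilde Y\hook\tilde\phi-\partial_t\tilde B
\]
is smooth, vanishes for $f\le5$, and vanishes at $t=0$.

For small $t<0$, drop the term $(1-\chi_5)t\tau_0$ and then interpolate
the functions $A_i$ linearly.  By convexity this joins $\tilde\phi(t)$
to the structure of Lemma~\ref{lem:normal} through cohomologous closed
$G_2$-structures on~$M$.

\subsection{A parabolic equation}

We seek a solution of the form $\tilde\phi+d\beta$, in a version of the
gauge of Bryant and Xu~\cite{BX}.  Norms, type decompositions and the
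Hodge Laplacian $\Delta$ are taken with respect to~$\tilde\phi(t)$, and
$\star$ denotes natural bilinear contractions.

A variation $\eta$ of the three-form changes the four-form by
${*}(\frac43\pi_1+\pi_7-\pi_{27})\eta$, see~\cite{Joyce}.  Write
$\pi_1\eta=u\tilde\phi$ and $\pi_7\eta={*}(\gamma\wedge\tilde\phi)$.
Since ${*}(\xi\wedge\tilde\phi)=2\pi_7\xi-\pi_{14}\xi$ for
two-forms~$\xi$, the variation of $\tau=-{*}d{*}\phi$ is
\[
  -d^*\eta+2d\gamma
  -\bigl(\tfrac73\nabla u\hook\tilde\phi+6\pi_7d\gamma\bigr)
  +\tilde\tau\star\eta .
\]
The bracket lies in $\Lambda^2_7$, so it equals $V\hook\tilde\phi$ for
a vector field~$V$.  Taking $\eta=d\beta$, we consider the equation
\begin{equation}\label{eq:gauged}
  \partial_t(\tilde B+\beta)=\tau(\tilde\phi+d\beta)
  +(\tilde Y+V)\hook(\tilde\phi+d\beta)-d(2\gamma+d^*\beta).
\end{equation}
Its exterior derivative is part~(i) of the theorem, with
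$X=\tilde Y+V$.  By the formula above, \eqref{eq:gauged} reads
\begin{equation}\label{eq:nonlinear}
  \cL\beta=\mathcal E+Q(\beta),\qquad
  \cL\beta=\partial_t\beta+\Delta\beta+\tilde\tau\star d\beta
  -\tilde Y\hook d\beta .
\end{equation}
Here $Q(\beta)$ is a sum of terms $d\beta\star\nabla d\beta$ and
$\tilde\tau\star d\beta\star d\beta$, with coefficients depending
smoothly on~$d\beta$.

The same formula defines $\cL$ on~$\cN$.  The subset $\{\rho=1\}$
of~$\cN$ is compact and meets every orbit of the dilations.  So all
geometric quantities on~$\cN$ obey the scale-invariant bounds.  For
example,
\[
  |\tau|+|Y|+|\partial_t\rho|+|\nabla^2\rho|\le C\rho^{-1},\qquad
  |\mathrm{Rm}|+|\partial_tg|\le C\rho^{-2},\qquad|\nabla\rho|\le C .
\]
The Weitzenb\"ock formula then gives a constant $C_0>0$ such that
\begin{equation}\label{eq:scalar}
  \cH|\beta|^2\le\rho^2|\cL\beta|^2\quad\text{on }\cN,\qquad
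  \text{where }\cH=\partial_t+d^*d-C_0\rho^{-2}.
\end{equation}

Let $C^j_\delta$, for $j=0,2$, be the weighted parabolic H\"older space
of two-forms with the following norm: take the scale-invariant
$C^{j,1/2}$ norm on a parabolic ball of radius $c\rho$, multiply
by~$\rho^{-\delta}$, and form the supremum.  The Schauder estimates
hold uniformly on these balls.

\subsection{The linear problem}

No initial condition is imposed in the next result.  Finitely many
parameters in the initial data are needed to remove the unstable modes
of the shrinker.

\begin{proposition}\label{prop:linear}
  There is a $\delta>2$ such that, for all small~$T$, the operator
  $\cL\colon C^2_\delta\to C^0_{\delta-2}$ on~$\cM_T$ has a right
  inverse~$R$ with norm bounded independently of~$T$.  For $t\le0$, the
  form $RF$ depends only on $F|_{t\le0}$ and not on~$k$.
\end{proposition}

\begin{proof}
  We first construct such an inverse $R_\cN$ on
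  $\cN\cap\{|t|\le T\}$.  By dilation we may take $T=1$.  Fix
  $\delta'>C_0+4$; we will choose $\delta\in(\delta'-1,\delta')$.  Let
  $\|F\|\le1$.  By the Schauder estimates it is enough to find a
  solution with controlled initial data and $|\beta|\le C\rho^\delta$.

  \emph{One time step.}  Put $\rho_1=\rho(\cdot,-1)\ge1$ on~$N_1$.  For
  $\ell\ge1$ and $K$ large, the function
  \[
    w=\rho_1^{2\ell}+(e^{K(t+1)}-1)\rho_1^{2\ell-2}
  \]
  satisfies $\cH w\ge\rho_1^{2\ell-2}$ for $-1\le t\le-\frac14$.
  Suppose $|\beta(-1)|\le\rho_1^\ell$ and $|F|\le\rho_1^{\ell-2}$.  By
  exhaustion, \eqref{eq:scalar} and the maximum principle, the equation
  $\cL\beta=F$ has a unique solution of polynomial growth on this
  interval, and
  \begin{equation}\label{eq:step}
    |\beta|^2\le w .
  \end{equation}

  Let $\mathcal B$ be the completion of the smooth compactly supported
  two-forms on~$N_1$ in the norm $\sup\rho_1^{-\delta'}|\beta|$.
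  Define $S\colon\mathcal B\to\mathcal B$ by solving $\cL\beta=0$ and
  sending $\beta(-1)$ to $4D_{1/2}^*\beta(-\frac14)$.  The factor~$4$
  makes the pull-back preserve pointwise norms.  The ratio
  $(\rho_1\circ D_{1/2})/\rho_1$ tends to~$\frac12$ at infinity, so
  \eqref{eq:step} gives
  \[
    \limsup_{a\to\infty}\|(1-\chi_a)S\|\le2^{-\delta'}.
  \]
  The operators $\chi_aS$ are compact, by interior estimates.  Hence,
  outside the disc of radius~$2^{-\delta'}$, the spectrum of~$S$
  consists of isolated eigenvalues of finite multiplicity.  Choose
  $\delta$ so that the circle of radius~$2^{-\delta}$ misses the
  spectrum.  Let $\pi_s$ and~$\pi_u$ be the spectral projections for
  its inside and its outside.  The image of $\pi_u$ has finite
  dimension.  By density, $\pi_u$ therefore has a linear section $e$
  with values in the smooth compactly supported forms.

  \emph{Negative times.}  For a solution of $\cL\beta=F$ put
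  $\beta_j=4^jD_{2^{-j}}^*\beta(-4^{-j})$.  Then
  $\beta_{j+1}=S\beta_j+G_j$, where $G_j$ depends linearly on~$F$
  alone.  By~\eqref{eq:step}, $\|G_j\|\le C2^{-j\delta}$.  Take the
  initial value
  \[
    \beta_0=-e\Bigl(\sum_{i\ge0}S^{-1-i}\pi_uG_i\Bigr).
  \]
  Then
  \[
    \pi_u\beta_j=-\sum_{i\ge j}S^{j-1-i}\pi_uG_i,\qquad
    \pi_s\beta_j=S^j\pi_s\beta_0+\sum_{i<j}S^{j-1-i}\pi_sG_i ,
  \]
  and both have norm at most $C2^{-j\delta}$.  Using~\eqref{eq:step}
  within each step, we get $|\beta|\le C_\Lambda\rho^\delta$ on each
  region $\rho^2\le\Lambda|t|$.

  For the remaining region put $r=f^{1/3}$ and
  $w=r^{2\delta}+Ktr^{2\delta-2}$.  If $K$ is large, then on
  $\{r^2\ge2K|t|\}$ we have $w\ge\frac12r^{2\delta}$ and
  $\cH w\ge r^{2\delta-2}$.  A multiple of $w$ dominates $|\beta|^2$ at
  $t=-1$ and on the lateral boundary of this region, and hence
  throughout it.  So $|\beta|\le C\rho^\delta$ for all $t<0$.  By the
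  Schauder estimates $\beta$ extends to $C\times\{0\}$.

  \emph{Positive times.}  Here $t\le\rho^2$.  For
  $w_\ell=(\rho^2+Kt)^\ell$ with $\ell\ge1$ this gives
  \[
    \cH w_\ell\ge\bigl(\ell(K-C)-C\ell^2-C_0(1+K)\bigr)w_{\ell-1}.
  \]
  As $\delta-1>C_0$, we may fix $K$ so that $\cH w_\ell\ge w_{\ell-1}$
  for $\ell=\delta-1,\delta,\delta+1$.

  Let $t_n\downarrow0$.  Solve $\cL\beta=F$ on $N_k\times[t_n,1]$ with
  initial value $(1-\chi_1(t_n^{-3/2}f))\beta(0)$.  These solutions
  satisfy $|\beta|^2\le Cw_\delta$, so they are uniformly bounded
  in~$C^2_\delta$.  A subsequence converges to a solution for $t>0$
  that takes the value $\beta(0)$ on~$C$.  The difference of two such
  solutions has squared norm at most
  $\epsilon(w_{\delta-1}+w_{\delta+1})$ for every $\epsilon>0$.
  Indeed, this holds where $\rho$ is very small or very large, and then
  elsewhere by the maximum principle.  So the solution is unique and is
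  linear in~$F$.  This defines~$R_\cN$.

  \emph{Patching.}  Given $F$ on~$\cM_T$, put
  $\beta'=\chi_3R_\cN(\chi_2F)$.  The form $F'=F-\cL\beta'$ vanishes
  for $f\le2$.  Fix a smooth parabolic operator $\cL'$ on
  $M_1\times[-T_0,T_0]$, with scalar principal part, that agrees with
  $\cL$ outside $\{f<1\}$.  Solve $\cL'\beta''=F'$ with
  $\beta''(-T)=0$.  The $C^{2,1/2}$ norm of $\beta''$ is at most
  $C\|F\|$.  By interpolation, the $C^{0,1/2}$ norms of $\beta''$ and
  $\nabla\beta''$ are at most $CT^\vartheta\|F\|$ for some
  $\vartheta>0$.  Now $R'F=\beta'+(1-\chi_1)\beta''$ satisfies
  \[
    \cL R'F=F-[\cL,\chi_1]\beta'' .
  \]
  The commutator has order one and is supported in $1\le f\le2$.  So
  $\cL R'$ is invertible by a Neumann series when $T$ is small, and we
  put $R=R'(\cL R')^{-1}$.  At each stage, the values for $t\le0$
  depend only on the data for $t\le0$.
\end{proof}

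\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
  The error $\mathcal E$ is smooth, is supported away from the singular
  orbits and vanishes at $t=0$.  So its norm in $C^0_{\delta-2}$ tends
  to zero with~$T$.  Since $|d\beta|\le C\|\beta\|\rho^{\delta-1}$ and
  $\delta>2$, on a small ball in~$C^2_\delta$ we have
  \[
    \|Q(\beta)-Q(\beta')\|\le
    C(\|\beta\|+\|\beta'\|)\,\|\beta-\beta'\| .
  \]
  For small~$T$ the map $\beta\mapsto R(\mathcal E+Q(\beta))$ is thus a
  contraction on the ball of radius $C\|\mathcal E\|$.  Its fixed point
  solves~\eqref{eq:nonlinear}.

  This equation is quasi-linear and parabolic.  Interior estimates show
  that $\beta$ is smooth for $t\ge-T/2$, with
  $|\nabla^j\beta|\le C_j\rho^{\delta-j}$.  Replace $T$ by $T/2$.  Then
  $\phi(t)=\tilde\phi+d\beta$ satisfies (i) and~(ii).  Part~(iii) holds
  for~$\tilde\phi$, and $d\beta$ is uniformly small, so it holds
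  for~$\phi(t)$.  Part~(iv) holds for every iterate of the contraction,
  by Proposition~\ref{prop:linear}, and so for the fixed point.
\end{proof}

\begin{remark}
  The initial data were adjusted in finitely many directions, and we do
  not claim that the singularity is stable.  Nor do we claim that the
  expanders of Theorem~\ref{thm:expander} are unique.
\end{remark}

\section{A compact example}
\label{sec:example}

It remains to find a negative plane in a compact manifold.

\begin{theorem}\label{thm:example}
  There is a compact simply-connected manifold $M_1$ with a
  torsion-free $G_2$-structure of holonomy~$G_2$ that can be deformed,
  through cohomologous closed $G_2$-structures, to one containing a
  negative plane.  The Laplacian flow of Theorem~\ref{thm:surgery}
  passes from $M_1$ to $M_k$, for $k=2$ or~$3$, and
  \[
    b_2(M_k)=b_2(M_1)-1 .
  \]
\end{theorem}

The manifold is a twisted connected sum~\cite{Kovalev,CHNP}.  As in the
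work of Kovalev and Nordstr\"om~\cite{KN}, the coassociative will be
fixed by an involution that reverses the three-form.  We first
construct the two building blocks.  For the standard theory of K3
surfaces we refer to~\cite{Huybrechts}.

\subsection{A holomorphic block}

Consider a quartic $S_0=\{P_1+P_2=0\}\subset\bP^3$, where $P_1$
and~$P_2$ are generic of bidegrees $(1,3)$ and $(3,1)$ in $(x_0,x_1)$
and $(x_2,x_3)$.  It is smooth.  The involution
$\iota=\operatorname{diag}(1,1,-1,-1)$ acts on it non-symplectically,
with fixed locus two lines $\Gamma,\Gamma'$.  The equations
$P_1=P_2=0$ give ten disjoint lines $C_1,\dots,C_{10}$ on~$S_0$ joining
$\Gamma$ to~$\Gamma'$.  The divisor of $P_1$ on~$S_0$ is
\begin{equation}\label{eq:divisor}
  3\Gamma+3\Gamma'+C_1+\dots+C_{10}.
\end{equation}

By Nikulin's classification~\cite{Nikulin}, the invariant lattice $N$
of~$\iota$ has rank~$12$ and discriminant group $(\bZ/2)^{10}$.  The
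twelve lines have non-degenerate intersection matrix, so they span
$N\otimes\bR$.  The lattice $N^\perp$ has rank~$10$ and the same
discriminant group.  It is therefore twice a unimodular lattice of
signature $(2,8)$, which must be odd.  So $N^\perp$ contains a
vector~$h_+$ with $h_+^2=2$.

Choose a very general $\kappa\in N^\perp\otimes\bR$ with $\kappa^2=2$
and $\kappa\cdot h_+=0$.  Let $S_-$ be a marked K3 surface with period
$h_++i\kappa$, so $\Pic S_-=N$.  We may assume that the hyperplane
class of~$S_0$ is nef on~$S_-$.

We claim that $S_-$ is again a quartic of the above kind.  Very
ampleness is obstructed only by classes in the Picard lattice, and
$N\subset\Pic S_0$, so $S_-$ is a smooth quartic.  The twelve classes
have degree one and square~$-2$, so they are lines.  By the Torelli
theorem $\iota$ acts on~$S_-$, linearly, and preserves each line.  It
fixes the ten points where the $C_i$ meet~$\Gamma$.  So it fixes
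$\Gamma$ pointwise, and similarly~$\Gamma'$.  An even quartic
containing $\Gamma$ would be singular along it.  Hence the equation of
$S_-$ has the form $P_1+P_2$, and \eqref{eq:divisor} holds on~$S_-$.

List the sixteen curves of~\eqref{eq:divisor}, with multiplicity, so
that the last two are $\Gamma$ and~$C_{10}$.  Starting from~$\bP^3$,
blow them up in turn, each as a curve on the proper transform of~$S_-$.
In the resulting threefold~$Z_-$ the surface $S_-$ is anticanonical and
has trivial normal bundle.  It is a fibre of the map $Z_-\to\bP^1$
given by the pencil $\langle P_1,P_2\rangle$.  The involution lifts
to~$Z_-$ and preserves every fibre.

Let $\mathcal D_j$ be the total transform of the $j$th exceptional
divisor, and $H$ the hyperplane class.  The classes
$H-\sum\epsilon_j\mathcal D_j$ with
$1\gg\epsilon_1\gg\dots\gg\epsilon_{16}>0$ are K\"ahler.  Their
restrictions to~$S_-$ fill an open subset of $N\otimes\bR$.  Fix one
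with very general restriction~$y$, and scale it so that $y^2=2$.

The fifteenth exceptional divisor is a ruled surface meeting $S_-$
transversely along~$\Gamma$.  The last blow-up changes it by blowing up
the point $\Gamma\cap C_{10}$; call the result~$E$.  The pencil makes
$E$ a $\bP^1$-fibration with fibre~$\Gamma$.  Since $b_2(E)=3$, there
is exactly one singular fibre, and
\begin{equation}\label{eq:E}
  E\setminus\Gamma\cong(\bR^2\times S^2)\mathbin\#\overline{\CP}{}^2 .
\end{equation}
Each K3 fibre near $S_-$ contains just one curve in the class
of~$\Gamma$, and $\iota$ fixes it pointwise.  So $E$ is a component of
the fixed locus of~$\iota$.

\subsection{A real block}

Let $(\omega_I^-,\omega_J^-,\omega_K^-)$ be the hyperK\"ahler triple
on~$S_-$ with classes $(y,h_+,\kappa)$.  Let $S_+$ be the same
manifold with the triple
\[
  (\omega_I^+,\omega_J^+,\omega_K^+)=(\omega_J^-,\omega_I^-,-\omega_K^-).
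\]
The involution acts on this triple by the signs $(-,+,-)$, so it is a
real structure on~$S_+$.  As $y$ and $\kappa$ are very general,
$\Pic S_+=\bZ h_+$.  Hence $S_+$ is a double plane $w^2=P(x)$, with $P$
a smooth real sextic and $\iota$ complex conjugation.  The real locus
$\Gamma\cup\Gamma'$ consists of two spheres, so
$\{P\ge0\}\subset\mathbb{RP}^2$ consists of two discs.  Let $D$ be the
one covered by~$\Gamma$.

The smooth Fano threefold
\[
  \{w^2=v^3+P(x)\}\subset\bP(1,1,1,2,3)
\]
contains $S_+=\{v=0\}$ as an anticanonical divisor.  Choose a generic
positive definite quadratic form~$Q(x)$.  The base curve of the pencil
$\langle v,Q\rangle$ is smooth and has no real points.  Blow it up to
obtain $Z_+\to\bP^1$, with a K\"ahler class restricting to~$h_+$
on~$S_+$.  The real points with $x\in D$ and $v<0$ form a component
$L_+$ of the real locus of $Z_+\setminus S_+$.  It is parametrised by
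$\{x\in D,\ w^2<P(x)\}$, so it is an open three-ball with
boundary~$\Gamma$.

\subsection{The connected sum}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
  By~\cite[Theorem~D]{HHN}, the manifolds $V_\pm=Z_\pm\setminus S_\pm$
  carry asymptotically cylindrical Calabi--Yau structures
  $(\omega_\pm,\Omega_\pm)$ in the chosen K\"ahler classes.  In
  cylindrical coordinates $(r_\pm,\vartheta_\pm)$ they converge
  exponentially to
  \[
    dr_\pm\wedge d\vartheta_\pm+\omega_I^\pm,\qquad
    (d\vartheta_\pm-i\,dr_\pm)\wedge(\omega_J^\pm+i\omega_K^\pm).
  \]
  We choose these coordinates equivariantly, so that conjugation
  on~$V_+$ reverses~$\vartheta_+$.  By the uniqueness
  result~\cite[Theorem~E]{HHN}, conjugation reverses~$\omega_+$ and
  $\iota$ preserves~$\omega_-$.  Both involutions reverse the real part
  of the holomorphic volume form, as one sees on the cylinder.

  Give $S^1\times V_\pm$ the structure
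  $d\theta_\pm\wedge\omega_\pm+\operatorname{Re}\Omega_\pm$.  On the
  first piece it is reversed by conjugation.  On the second it is
  reversed by $\iota$ combined with $\theta_-\mapsto-\theta_-$.  The
  twisted connected sum $M_1$ glues the pieces along a long neck, with
  $\theta_\pm=\vartheta_\mp$.  On the neck both involutions act by
  $\iota$ on the K3 factor, fix $\theta_+$ and reverse~$\theta_-$.  So
  they define an involution of~$M_1$.  Averaging the primitives used in
  the cut-off, we obtain a closed $G_2$-structure~$\phi$ that this
  involution reverses.  For a long enough neck, $\phi$ is uniformly
  close to a cohomologous torsion-free
  structure~\cite[Theorem~3.12]{CHNP}.  The segment between the two
  consists of closed $G_2$-structures.

  The threefolds $Z_\pm$ are simply-connected.  A meridian of $S_\pm$
  bounds a disc in a fibre of the last exceptional divisor, so $V_\pm$
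  are simply-connected too.  By van Kampen's theorem so is~$M_1$, and
  the torsion-free structure has holonomy~$G_2$~\cite{Joyce}.

  One component $L$ of the fixed locus is the union of $S^1\times L_+$
  and a copy of $E\setminus\Gamma$.  It is coassociative, since the
  involution reverses~$\phi$.  The two parts are glued along
  $S^1\times\Gamma$ by a map that preserves the projection to~$S^1$.
  Such a map extends over $S^1\times B^3$, because
  $\operatorname{Diff}(S^2)\simeq\operatorname O(3)$.  So
  \eqref{eq:E} gives
  $L\cong S^4\mathbin\#\overline{\CP}{}^2=\overline{\CP}{}^2$, in the
  complex orientation of~$E$.  On~$E$ the forms $(v\hook\phi)|_L$ are
  spanned by $\omega_-$ and real parts of $(2,0)$-forms, which are
  self-dual for that orientation.  Thus $L$ is a negative plane, and
  Theorem~\ref{thm:surgery} applies.

  We finish by computing the Betti numbers, with real coefficients.
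  Let $j<15$ be an earlier blow-up of~$\Gamma$.  The class
  $\mathcal D_{15}-\mathcal D_j$ restricts to zero on~$S_-$, so it
  extends by zero to a class $\xi\in H^2(M_1)$.  Consider the ruling of
  the fifteenth exceptional divisor through $\Gamma\cap C_{10}$.  Its
  proper transform lies in $E\setminus\Gamma$ and pairs with $\xi$ to
  give~$-1$.  Hence $\xi|_L\ne0$.

  Let $M^\circ$ be the complement of a tubular neighbourhood of~$L$, so
  $\partial M^\circ=Z$.  Let $I\subset H^2(Z)\cong\bR^2$ be the image
  of $H^2(M^\circ)$.  The group $H^2(N_k)$ injects into $H^2(Z)$ as the
  line $I_k$ spanned by $\omega_i-\omega_j$, where
  $\{i,j,k\}=\{1,2,3\}$.  The class $\xi$ shows that $I\supset I_1$.  By
  Stokes' theorem the cubic form of~$Z$ vanishes on~$I$, whereas
  \[
    (\omega_2-\omega_3)^2\wedge(\omega_1-\omega_3)
    =-2\,\omega_1\wedge\omega_2\wedge\omega_3 .
  \]
  So $I=I_1$.  As $H^1(Z)=0$, the Mayer--Vietoris sequence identifies
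  $H^2(M_k)$ with the preimage of $I_k$ in $H^2(M^\circ)$.  This is the
  whole space for $k=1$ and has codimension one for $k=2,3$.
\end{proof}

\end{document}
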